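# Braided graded extensions without the second obstruction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Davydov and Nikshych classified the braided graded extensions of a finite braided tensor category $\mathcal B$ subject to two cohomological obstructions. For every $\mathcal B$, we replace the second obstruction by finitely many equations between braiding scalars. We prove that these equations are always solvable for a large class of Müger centers, including all pointed fusion categories. For such $\mathcal B$ the classification reduces to quadratic forms. We do not assume that $\mathcal B$ is semisimple or pivotal.

As applications, every slightly degenerate finite braided tensor category has exactly sixteen minimal nondegenerate extensions, and every super-modular category has a minimal modular extension.

## 1. Introduction

Throughout, $k$ is algebraically closed, tensor categories are finite, and $A$ is a finite abelian group. Let $\mathcal B$ be a braided tensor category, and put $c^2_{X,Y}=c_{Y,X}c_{X,Y}$. Let $\mathcal E$ be its Müger center and $\Gamma$ the group of invertible objects of $\mathcal E$. For an invertible object $g$, let $q(g)$ be the scalar $c_{g,g}$. For a quadratic form $p$, put $\partial p(x,y)=p(x+y)/p(x)p(y)$.

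An *$A$-extension* of $\mathcal B$ is a faithfully graded braided tensor category $\bigoplus_{a\in A}\mathcal C_a$ with $\mathcal C_0=\mathcal B$. Its components are invertible braided $\mathcal B$-module categories, so it induces a homomorphism $\phi:A\to\mathrm{Pic}_{br}(\mathcal B)$. A homomorphism arising in this way is *realizable*.

Self-braiding defines a quadratic function $Q:\mathrm{Pic}_{br}(\mathcal B)\to\Gamma$. We call $\phi$ *isotropic* if $Q\circ\phi=1$. Each $\mathcal M\in\mathrm{Pic}_{br}(\mathcal B)$ has a *monodromy* $\mu_{\mathcal M}\in\mathrm{Aut}_\otimes(\mathrm{id}_{\mathcal E})$, recalled in §2. Its value on $L\in\Gamma$ is written $[\mathcal M,L]$.

### Previous results

The main theorem of Davydov and Nikshych [DN, Theorem 8.18] identifies $A$-extensions with braided monoidal 2-functors $A\to\mathbf{Pic}_{br}(\mathcal B)$. It implies that $\phi$ is realizable if and only if it is isotropic and one of its lifts to a braided monoidal functor has vanishing obstruction in $H^4_{br}(A,k^\times)$.

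They compute this second obstruction for symmetric extensions of symmetric fusion categories. They also compute it for zestings of an extension already known to exist; see also [DGPRZ].

Call $\mathcal B$ *slightly degenerate* if $\operatorname{char}k\ne2$ and $\mathcal E\simeq\mathrm{sVec}$, with odd line $e$. Johnson-Freyd and Reutter [JFR] proved that the second obstruction to a minimal nondegenerate extension vanishes for slightly degenerate *fusion* categories in *characteristic zero*. Ostrik and Yu [OY] had treated the weakly group-theoretical case.

To my knowledge, two questions have remained open.

- Does the theorem of [JFR] hold without semisimplicity? This is raised in [Ne] and [DS, §1.2].
- Does every super-modular category have a minimal *modular* extension? This question goes back to Müger [Mü]. In [JFR, §1.3] it is answered for pseudo-unitary categories and left open in general.

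### New results

Suppose there is a surjective symmetric tensor functor $\Phi:\mathcal E\to\mathcal V$, where $\mathcal V$ is $\mathrm{Vec}$ or $\mathrm{sVec}$. Put $G=\mathrm{Aut}_\otimes(\Phi)$, and let $z\in G$ be the parity automorphism. Monodromies give central elements of $G$. Each $L\in\Gamma$ gives a character of $G$, with $L(z)=q(L)$.

In characteristic zero $\Phi$ always exists, $G$ is finite, and $\Gamma=\mathrm{Hom}(G,k^\times)$, by Deligne's theorem [EGNO, §9.11]. If $\mathcal E$ is a pointed fusion category, then $\Phi$ exists in every characteristic and $G=\mathrm{Hom}(\Gamma,k^\times)$.

Let $\mathrm{Met}(\phi)$ be the set of isomorphism classes of abelian group extensions $0\to\Gamma\to\tilde A\to A\to0$ equipped with a quadratic form $p$ such that
$$p|_\Gamma=q,\qquad \partial p(L,x)=[\phi(\bar x),L].$$

**Theorem 1.** *Suppose that $\mathcal E$ is a pointed fusion category, or that $\operatorname{char}k=0$ and $Z(G)\cap[G,G]=1$. Then every isotropic $\phi$ is realizable, and there is a noncanonical bijection*
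$$\{A\text{-extensions of }\mathcal B\}/\!\simeq\quad\longleftrightarrow\quad\bigsqcup_{\phi\ \mathrm{isotropic}}\mathrm{Met}(\phi).$$
*More generally, whenever $\Phi$ exists, an isotropic $\phi$ is realizable under the following hypothesis.*

(H) *The characters $L\in\Gamma$ separate the elements of the subgroup of $G$ generated by $z$ and all $\mu_{\phi(a)}$.*

Example 3.4 shows that (H) cannot be dropped. The next theorem needs no hypothesis on $\mathcal B$.

Write $A=\bigoplus\mathbb Z/n_i$ as a quotient of $\Lambda=\bigoplus\mathbb Zx_i$. A *cover* of $\phi$ is an extension $\mathcal D$ of $\mathcal B$, graded by a finite quotient of $\Lambda$, in which $\mathcal D_x$ has class $\phi(\bar x)$ for all $x\in\Lambda$. If an invertible $g\in\mathcal D$ centralizes $\mathcal B$, its double braiding with $\mathcal D_x$ is a scalar $b(g,x)$.

**Theorem 2.** *Let $\mathcal B$ be arbitrary and $\phi$ isotropic.*

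(a) *Covers exist. Given any cover $\mathcal D$, the homomorphism $\phi$ is realizable if and only if there are invertible objects $g_i\in\mathcal D_{n_ix_i}$ centralizing $\mathcal B$ such that, with $d_{ij}=\gcd(n_i,n_j)$,*
$$q(g_i)=b(g_i,x_i)^{n_i/2}\ \ (n_i\text{ even}),\qquad b(g_i,x_j)^{n_j/d_{ij}}=b(g_j,x_i)^{n_i/d_{ij}}\ \ (i<j).\tag{$*$}$$

(b) *The homomorphism $\phi$ is realizable if and only if its restriction to the following subgroup is realizable:*
$$A_0=\{a\in A:[\phi(a),L]=1\text{ for all }L\in\Gamma\text{ with }q(L)=1\}.$$

The last theorem answers both questions above.

**Theorem 3.** *Let $\mathcal B$ be slightly degenerate, not necessarily semisimple, in any characteristic other than $2$.*

(a) *We have $\mathrm{Pic}_{br}(\mathcal B)\cong(\mathbb Z/2)^2$. For every $A$, the classes of $A$-extensions of $\mathcal B$ are in bijection with those of $\mathrm{sVec}$.*

(b) *Up to equivalence of extensions, $\mathcal B$ has exactly $16$ minimal nondegenerate extensions.*

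(c) *Every ribbon structure on $\mathcal B$ extends to at least one of them.*

For fusion categories in characteristic zero, (a) and (b) follow from [JFR]. The enumeration in Theorem 1, once realizability is known, comes from [DN]. The new content of Theorem 1 is realizability.

### Method and credit

The main tool is a Gauss sum with values in the Grothendieck ring, defined without a pivotal structure. We prove that it is a unit for every nondegenerate category, and evaluate it at the Frobenius–Perron character.

Theorem 4.2 generalizes the semisimple formula for the trace of the twist on an induced object [Os, Theorem 2.5]. The pairing on projectives comes from the theory of modified traces; see [CGHP]. The sign in Proposition 5.1 plays the role of the Klein invariant of [JFR]. Testing it with a Gauss sum was suggested by the use of $\mathbb{CP}^2$ to detect the $w_2w_3$ anomaly [WWW].

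Section 6 uses the half-braided algebras of [JFR]. As in [DS], it uses [CSZ] to pass to exact module categories.

## 2. Results used

We suppress associators. Tensor subcategories and images of functors are closed under subquotients, and $\mathcal K'$ denotes a centralizer. The projective cover of a simple object $V$ is $P_V$. Quadratic forms take values in the divisible group of roots of unity of $k$.

### Finite tensor categories

**(T1)** [Sh] For a tensor subcategory $\mathcal K$ of a braided tensor category $\mathcal D$,
$$\mathrm{FPdim}\,\mathcal K\cdot\mathrm{FPdim}\,\mathcal K'=\mathrm{FPdim}\,\mathcal D\cdot\mathrm{FPdim}(\mathcal K\cap\mathcal D'),\qquad\mathcal K''=\mathcal K\vee\mathcal D'.$$
Moreover $\mathcal D$ is nondegenerate, meaning $\mathcal D'=\mathrm{Vec}$, if and only if $\mathcal D\boxtimes\mathcal D^{rev}\to\mathcal Z(\mathcal D)$ is an equivalence.

**(T2)** [EGNO, §§7.16, 8.6, 8.10] The center $\mathcal Z(\mathcal C)$ is nondegenerate, of dimension $(\mathrm{FPdim}\,\mathcal C)^2$. Nondegenerate categories are *unimodular*: the socle of $P_{\mathbf 1}$ is $\mathbf 1$.

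**(T3)** [EGNO, Chapter 6] Let $F:\mathcal C\to\mathcal D$ be a surjective tensor functor. It preserves projectives, and every object of $\mathcal D$ is a quotient of some $F(X)$. With $\mathrm{reg}_{\mathcal C}=\sum_V\mathrm{FPdim}(V)[P_V]$,
$$F(\mathrm{reg}_{\mathcal C})=\frac{\mathrm{FPdim}\,\mathcal C}{\mathrm{FPdim}\,\mathcal D}\,\mathrm{reg}_{\mathcal D}.$$
If the two dimensions agree, $F$ is an equivalence. An $A$-extension multiplies the dimension by $|A|$.

**(T4)** [EGNO, Chapter 7 and §8.5] Let $\mathcal M$ be an indecomposable exact $\mathcal C$-module category. Then $\mathcal A=\mathrm{End}_{\mathcal C}(\mathcal M)$ is a tensor category with the same dimension as $\mathcal C$. The functor $\mathcal Z(\mathcal C)\to\mathcal A$, $V\mapsto V*-$, is surjective. It is the composite of an equivalence $\mathcal Z(\mathcal C)\simeq\mathcal Z(\mathcal A)$, braided up to reversal, and the forgetful functor.

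**(T5)** [CSZ] If $S$ is a simple algebra in $\mathcal C$, then its category of modules $\mathcal C_S$ is exact and indecomposable.

Half-braidings are written $\gamma_Y:V\otimes Y\to Y\otimes V$. For $X\in\mathcal B$, put $X^+=(X,c_{X,-})$ and $X^-=(X,c_{-,X}^{-1})$. By inspection, the centralizer of $\mathcal B^\pm$ in $\mathcal Z(\mathcal B)$ is $\mathcal B^\mp$. Hence (T1) gives
$$\mathcal B^+\vee\mathcal B^-=(\mathcal E^+)'.\tag{1}$$
If $\mathcal B$ is slightly degenerate, double braiding with $e^+$ therefore gives a faithful grading $\mathcal Z(\mathcal B)=\mathcal Z_+\oplus\mathcal Z_-$, with $\mathcal Z_+=\mathcal B^+\vee\mathcal B^-$.

### Extension theory

A *braided module* is a $\mathcal B$-module category with natural automorphisms $\sigma_{X,M}$ of $X*M$ satisfying
$$\sigma_{X,Y*M}=c_{Y,X}(Y*\sigma_{X,M})c_{X,Y},\tag{2}$$
$$\sigma_{X\otimes Y,M}=(X*\sigma_{Y,M})\,c_{Y,X}(Y*\sigma_{X,M})c_{Y,X}^{-1}.\tag{3}$$
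On a component of an extension, $\sigma=c^2$. Let $\alpha^\pm$ be the restrictions to $\mathcal B^\pm$ of the functor $V\mapsto V*-$.

**(E1)** [DN, §§4.1, 5.2] A module braiding is the same as a tensor isomorphism $\alpha^+\cong\alpha^-$. A module is invertible if and only if $\alpha^\pm$ are equivalences. It is then exact and indecomposable.

For invertible $\mathcal M$ and $X\in\mathcal E$, equation (2) makes $\sigma_{X,-}$ an automorphism of $\alpha^+(X)$. So it comes from a unique automorphism of $X$. By (3), these automorphisms form a tensor automorphism $\mu_{\mathcal M}$ of $\mathrm{id}_{\mathcal E}$. The resulting pairing $[\mathcal M,L]$ is the bimultiplicative Whitehead bracket of [DN, §5.3].

**(E2)** [DN, §§2.6, 8.3] A homomorphism $\phi$ lifts to a braided monoidal functor into the 1-truncation of $\mathbf{Pic}_{br}(\mathcal B)$ if and only if it is isotropic. The isomorphism classes of lifts form a torsor over $\mathrm{Ext}(A,\Gamma)$. A lift comes from an extension if and only if its obstruction in $H^4_{br}(A,k^\times)$ vanishes. Two extensions with isomorphic lifts differ by twisting with a quadratic form on $A$. These constructions commute with pullback in $A$.

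**(E3)** (Eilenberg–Mac Lane; see [DN, §2.1].) With $A_2$ the 2-torsion subgroup, there is a natural exact sequence
$$0\to\mathrm{Hom}(A_2,k^\times)\to H^4_{br}(A,k^\times)\to\mathrm{Ext}(A,\mathrm{Hom}(A,k^\times)).$$

**(E4)** [DN, §8.6] If $\phi$ is realizable, the number of classes of extensions inducing it is $|\{PW^2=0\}|\cdot|\mathrm{coker}\,PW^1|$. The Pontryagin–Whitehead maps $PW^1$ and $PW^2$ depend only on $A$, on $(\Gamma,q)$, and on the pairing $[\phi(a),L]$.

## 3. Covers and the proof of Theorem 2

Let $\mathcal D$ be an extension of $\mathcal B$ graded by a finite quotient of a lattice $\Lambda$.

A tensor automorphism $\nu$ of $\mathrm{id}_{\mathcal D}$ that is trivial on $\mathcal B$ is scalar on each component. Indeed, fix a simple $Y'\in\mathcal D_{-x}$. Then $\nu_{Y'}$ is a scalar, and $\nu_Y\otimes\nu_{Y'}=\mathrm{id}$ for all $Y\in\mathcal D_x$.

Let $J(\mathcal D)$ be the finite abelian group of invertible objects centralizing $\mathcal B$. Applying the preceding remark to $c^2_{g,-}$ defines the bicharacter $b:J(\mathcal D)\times\Lambda\to k^\times$. For $g'\in J(\mathcal D)$ of degree $x$, we have $\partial q(g,g')=b(g,x)$.

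For a quadratic form $p$ on $\Lambda$ and sufficiently divisible $N$, define the *twist*
$$\mathcal D^p=\bigoplus_{x\in\Lambda/N\Lambda}\mathcal D_x\boxtimes k_x\ \subset\ \mathcal D\boxtimes\mathcal C(\Lambda/N\Lambda,p).$$
Here $\mathcal C(\Lambda/N\Lambda,p)$ is the pointed braided fusion category with form $p$ and simple objects $k_x$. Twisting does not change the components as braided modules. The case $p=1$ is pullback.

**Lemma 3.1.** *An isotropic $\phi$ has a cover. Any two covers become equivalent after pulling back and twisting one of them.*

*Proof.* Let $\Lambda_0=\ker(\Lambda\to A)$. For a finite abelian group $T$, the group $\mathrm{Ext}(A,T)$ is a quotient of $\mathrm{Hom}(\Lambda_0,T)$. So pullback to $\Lambda/N\Lambda$ kills it once $N\Lambda\subset|T|\Lambda_0$.

Choose a lift of $\phi$. By (E3), after a suitable pullback its obstruction lies in $\mathrm{Hom}((\Lambda/N\Lambda)_2,k^\times)$. The map $\Lambda/2N\Lambda\to\Lambda/N\Lambda$ is zero on 2-torsion, so one more pullback kills the obstruction. By (E2), this gives a cover.

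Pull two covers back to a common grading group. Their lifts differ by an Ext class, which a further pullback kills. Now apply (E2). ∎

Let $\Lambda_0\subset\Lambda$ be any sublattice of finite index. A *section on $\Lambda_0$* is a homomorphism $s:\Lambda_0\to J(\mathcal D)$ with $s(h)\in\mathcal D_h$. A quadratic form $p$ on $\Lambda$ *matches* $s$ if
$$q(s(h))=p(h),\qquad b(s(h),x)=\partial p(h,x)\qquad(h\in\Lambda_0,\ x\in\Lambda).$$

**Lemma 3.2.** *Let $x_i$ be a basis of $\Lambda$ such that the $n_ix_i$ form a basis of $\Lambda_0$. A section $s$ has a matching form if and only if the objects $g_i=s(n_ix_i)$ satisfy $(*)$.*

*Proof.* A quadratic form is freely specified by $p_i=p(x_i)$ and $p_{ij}=\partial p(x_i,x_j)$ for $i<j$. It matches $s$ exactly when
$$(p_i^{n_i})^{n_i}=q(g_i),\quad(p_i^{n_i})^2=b(g_i,x_i),\quad p_{ij}^{n_i}=b(g_i,x_j),\quad p_{ij}^{n_j}=b(g_j,x_i).$$
In a divisible group, the system $y^m=u$, $y^n=v$ is solvable if and only if $u^{n/d}=v^{m/d}$, where $d=\gcd(m,n)$. This gives $(*)$, together with the condition $q(g_i)^2=b(g_i,x_i)^{n_i}$ for odd $n_i$. The latter always holds, since both sides equal $c^2_{g_i,g_i}$. ∎

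**Proposition 3.3.** *Let $\mathcal D$ be a cover of $\phi$, and let $\Lambda_0=\ker(\Lambda\to A)$. Sections on $\Lambda_0$ exist, and $\phi$ is realizable if and only if some section has a matching form.*

*Proof.* For $h\in\Lambda_0$ there is an equivalence of braided modules $\mathcal B\to\mathcal D_h$. The image $g$ of $\mathbf 1$ centralizes $\mathcal B$, and $g\otimes g^*=\underline{\mathrm{End}}(g)\cong\mathbf 1$. Since $\Lambda_0$ is free, sections exist.

Suppose $\mathcal C$ realizes $\phi$. By Lemma 3.1, a pullback of $\mathcal D$ is equivalent to some $\mathcal C^p$. The section $h\mapsto\mathbf 1\boxtimes k_h$ of $\mathcal C^p$ is matched by $p$. Sections of $\mathcal D$ and of its pullback correspond, with the same $q$ and $b$.

Conversely, let $p$ match $s$. Form $\mathcal D^{1/p}$ with $N$ so divisible that $N\Lambda\subset\ker s$. The objects $s(h)\boxtimes k_h$, for $h\in\Lambda_0/N\Lambda$, are transparent and have trivial self-braiding. So their direct sum is a transparent commutative algebra $R$, the group algebra of $\Lambda_0/N\Lambda$.

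The category $\mathcal C$ of $R$-modules is braided and $A$-graded. The free module functor is braided monoidal. Since multiplication between homogeneous components of $R$ is invertible, this functor restricts to equivalences
$$\mathcal D_x\boxtimes k_x\longrightarrow\mathcal C_{\bar x},$$
whose inverses take the component of degree $x$. Thus every module is free, $\mathcal C$ is rigid, and $\mathcal C$ realizes $\phi$. ∎

These three statements prove Theorem 2(a).

*Proof of Theorem 2(b).* An extension realizing $\phi$ restricts to one realizing $\phi|_{A_0}$.

Conversely, suppose $\phi|_{A_0}$ is realizable. Let $\mathcal D$ be a cover of $\phi$, and let $\Lambda'\subset\Lambda$ be the preimage of $A_0$. The components of $\mathcal D$ with degrees in $\Lambda'$ form a cover of $\phi|_{A_0}$. So there are a section $s$ on $\Lambda_0$ and a form $p$ on $\Lambda'$ matching it there.

Extend $p$ to $\Lambda$ by choosing adapted bases and extracting roots. Then
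$$\delta(h,x)=\partial p(h,x)\,b(s(h),x)^{-1}$$
is a bicharacter on $\Lambda_0\times\Lambda/\Lambda'$.

Put $\Gamma_0=\ker(q|_\Gamma)$. By the definition of $A_0$, the characters $b(L,-)$ with $L\in\Gamma_0$ separate the points of $\Lambda/\Lambda'$. Hence they exhaust its characters. Since $\Lambda_0$ is free, there is a homomorphism $\lambda:\Lambda_0\to\Gamma_0$ with $b(\lambda(h),x)=\delta(h,x)$.

The section $h\mapsto s(h)\otimes\lambda(h)$ has the same self-braidings as $s$, because $s(h)$ centralizes $\mathcal B$. It is therefore matched by $p$ on all of $\Lambda$. ∎

**Example 3.4.** Let $k=\mathbb C$. The group $\tilde G=SL_4(\mathbb F_5)$ is perfect, and its center gives a grading $|X|\in\mathbb Z/4$ of $\mathrm{Rep}\,\tilde G$. Put $p(x,y)=(-1)^{xy}$ on $\mathbb Z/4\times\mathbb Z/2$. Let
$$\mathcal D\subset\mathrm{Rep}\,\tilde G\boxtimes\mathcal C(\mathbb Z/4\times\mathbb Z/2,p)$$
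be spanned by the objects $X\boxtimes k_{(x,y)}$ with $|X|=x+2y$. Grade it by $x$. Then $\mathcal D_0\simeq\mathcal B:=\mathrm{Rep}(\tilde G/\{\pm1\})$.

The only invertible object of $\mathcal D_2$ is $g=\mathbf 1\boxtimes k_{(2,1)}$, and it centralizes $\mathcal B$. So $\mathcal D$ covers an isotropic $\phi:\mathbb Z/2\to\mathrm{Pic}_{br}(\mathcal B)$. But $q(g)=1$ and $b(g,1)=-1$. Hence $\phi$ is not realizable.

## 4. Gauss elements

A *pairing* on a tensor category $\mathcal C$ is a family of bilinear maps
$$\langle\ ,\ \rangle:\mathrm{Hom}(P,\mathbf 1)\times\mathrm{Hom}(\mathbf 1,P)\to k\qquad(P\text{ projective})$$
such that $\langle\alpha f,\beta\rangle=\langle\alpha,f\beta\rangle$ for all morphisms $f$ between projectives.

A pairing is determined by its values on indecomposable projectives, and only $P_{\mathbf 1}$ can contribute. So every pairing is zero unless $\mathcal C$ is unimodular.

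If $\mathcal C$ is unimodular, the functors $P\mapsto\mathrm{Hom}(\mathbf 1,P)$ and $P\mapsto\mathrm{Hom}(P,\mathbf 1)^*$ on projectives are both the simple functor supported at $P_{\mathbf 1}$. Then the pairings form a one-dimensional space, and every nonzero pairing is perfect.

For a braided $\mathcal C$ with a pairing, put $\tilde{\mathrm{ev}}_X=\mathrm{ev}_X\,c_{X,X^*}$ and define
$$\omega(P)=\langle\tilde{\mathrm{ev}}_P,\mathrm{coev}_P\rangle,\qquad\Omega_{\mathcal C}=\sum_{V\text{ simple}}\omega(P_V)[V]\ \in\ \mathrm{Gr}(\mathcal C)\otimes k.$$
The number $\omega(P)$ is independent of the choice of dual, invariant under isomorphism, and additive on direct sums.

For unimodular $\mathcal C$ we use a nonzero pairing, so the *Gauss element* $\Omega_{\mathcal C}$ is defined up to $k^\times$. By uniqueness of pairings, $\Omega_{\mathcal C\boxtimes\mathcal D}=\Omega_{\mathcal C}\boxtimes\Omega_{\mathcal D}$ up to $k^\times$.

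**Lemma 4.1.** *Let $\mathcal C$ be braided and unimodular, and let $P$ be projective.*

(a) *We have $\omega(P^*)=\omega(P)$, and $P_V^*\cong P_{V^*}$ for simple $V$.*

(b) *If $g$ is invertible and $c^2_{g,P}$ is a scalar $t$, then $\omega(g\otimes P)=q(g)^{-1}t^{-1}\omega(P)$.*

*Proof.* (a) The maps $\tilde{\mathrm{ev}}_P$ and $c_{P^*,P}^{-1}\mathrm{coev}_P$ exhibit $P$ as a left dual of $P^*$. Hence
$$\omega(P^*)=\langle\tilde{\mathrm{ev}}_P\,c_{P^*,P},\ c_{P^*,P}^{-1}\mathrm{coev}_P\rangle=\omega(P).$$
Next, perfectness gives
$$\mathrm{Hom}(P^*,V^*)\cong\mathrm{Hom}(\mathbf 1,P\otimes V^*)\cong\mathrm{Hom}(P\otimes V^*,\mathbf 1)^*\cong\mathrm{Hom}(P,V^{**})^*.$$
Since $V^{**}\cong V$, this proves $P_V^*\cong P_{V^*}$.

(b) The Drinfeld isomorphism is defined by $\tilde{\mathrm{ev}}_X=\mathrm{ev}_{X^*}(u_X\otimes X^*)$. It satisfies $u_X\otimes u_Y=u_{X\otimes Y}c^2_{X,Y}$ [EGNO, §8.9]. Therefore
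$$\tilde{\mathrm{ev}}_{g\otimes P}=t^{-1}\,\tilde{\mathrm{ev}}_g(g\otimes\tilde{\mathrm{ev}}_P\otimes g^*).$$
Also $c_{g,g^*}^{-1}=q(g)\,\mathrm{coev}_g\mathrm{ev}_g$, so $\tilde{\mathrm{ev}}_g\mathrm{coev}_g=q(g)^{-1}$.

Put $j=(g\otimes c_{g^*,P\otimes P^*})(\mathrm{coev}_g\otimes P\otimes P^*)$. Naturality gives
$$j\,\mathrm{coev}_P=\mathrm{coev}_{g\otimes P},\qquad\tilde{\mathrm{ev}}_{g\otimes P}\,j=q(g)^{-1}t^{-1}\tilde{\mathrm{ev}}_P.$$
Moving $j$ across the pairing proves (b). ∎

Let $\mathcal D$ be a unimodular extension of $\mathcal B$, and write $\Omega_y$ for the part of $\Omega_{\mathcal D}$ of degree $y$. For $g\in J(\mathcal D)$ of degree $h$, the lemma gives
$$\Omega_y^*=\Omega_{-y},\qquad[g]\,\Omega_y=q(g)\,b(g,y)\,\Omega_{y+h}.\tag{4}$$

**Theorem 4.2.** *Let $\mathcal C$ be a unimodular tensor category, and let $U:\mathcal Z(\mathcal C)\to\mathcal C$ be the forgetful functor. Then $U(\Omega_{\mathcal Z(\mathcal C)})$ is a nonzero multiple of $[\mathbf 1]$.*

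*Proof.* Fix nonzero pairings on $\mathcal C$ and on $\mathcal Z=\mathcal Z(\mathcal C)$. Let $I$ be the left adjoint of $U$, with unit $\eta$. It preserves projectives. For simple $X$ we have $I(P_X)=\bigoplus_V P_V^{\oplus[UV:X]}$. So the coefficient of $[X]$ in $U(\Omega_{\mathcal Z})$ is $\omega(IP_X)$. It suffices to find $\zeta\in k$ such that
$$\zeta\,\omega(IP)=\dim\mathrm{Hom}(P,\mathbf 1)\quad\text{for all projective }P.\tag{5}$$

*Step 1: a natural map $\varepsilon:UI\to\mathrm{id}$.* We have $UI(X)=\int^YY^*\otimes X\otimes Y$; see [Sh, §2]. Equivalently,
$$f\longmapsto(Y\otimes f)\,\gamma_Y\,(\eta_X\otimes Y)$$
is a bijection from $\mathrm{Hom}(UIX,W)$ to the families $X\otimes Y\to Y\otimes W$ natural in $Y$. By right exactness, such a family may be specified on projective $Y$.

For projective $Y$, let $\alpha_i:Y\to\mathbf 1$ and $\beta_i:\mathbf 1\to Y$ be dual bases for the pairing. Define $\varepsilon_X$ by
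$$(Y\otimes\varepsilon_X)\,\gamma_Y\,(\eta_X\otimes Y)=\sum_i(\beta_i\otimes X)(X\otimes\alpha_i).\tag{6}$$
The right side is natural in $X$. It is natural in $Y$ by the defining property of a pairing.

For $V\in\mathcal Z$, adjunction gives an isomorphism $\pi:I(X\otimes V)\to I(X)\otimes V$ with $\pi\eta_{X\otimes V}=\eta_X\otimes V$. We claim that
$$\varepsilon_{X\otimes V}=(\varepsilon_X\otimes V)\pi.\tag{7}$$
Under the bijection above, the right side corresponds to
$$\sum_i(\beta_i\otimes X\otimes V)(X\otimes\alpha_i\otimes V)(X\otimes\gamma^V_Y).$$
Since $(\alpha_i\otimes V)\gamma^V_Y=V\otimes\alpha_i$, this is the family defining $\varepsilon_{X\otimes V}$.

*Step 2: comparison of pairings.* On $\mathrm{Hom}_{\mathcal Z}(IP,\mathbf 1)\times\mathrm{Hom}_{\mathcal Z}(\mathbf 1,IP)$, consider the two forms $\langle\alpha,\beta\rangle_{\mathcal Z}$ and $\langle\alpha\eta_P,\varepsilon_P\beta\rangle_{\mathcal C}$.

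Morphisms $I(f)$ can be moved across both forms. So both are determined by their values for indecomposable $P$. The first space is $\mathrm{Hom}(P,\mathbf 1)$, and the second is dual to it. Hence both spaces are one-dimensional for $P=P_{\mathbf 1}$ and zero for the other indecomposables. Thus there is a single $\zeta\in k$ such that, for all projective $P$,
$$\langle\alpha\eta_P,\varepsilon_P\beta\rangle_{\mathcal C}=\zeta\langle\alpha,\beta\rangle_{\mathcal Z}.\tag{8}$$

*Step 3: the computation.* Put $M=IP$. Apply (8) to the projective $P\otimes M^*$, and use (7):
$$\zeta\,\omega(M)=\big\langle\mathrm{ev}_M\gamma^M_{M^*}(\eta_P\otimes M^*),\ (\varepsilon_P\otimes M^*)\mathrm{coev}_M\big\rangle.$$
The second argument equals $(P\otimes\varepsilon_P^*)\mathrm{coev}_P$. Move $P\otimes\varepsilon_P^*$ across the pairing, use naturality of $\gamma^M$, and then apply (6) with $Y=P^*$:
$$\begin{aligned}\zeta\,\omega(M)&=\big\langle\mathrm{ev}_P(P^*\otimes\varepsilon_P)\gamma^M_{P^*}(\eta_P\otimes P^*),\ \mathrm{coev}_P\big\rangle\\&=\sum_i\big\langle\alpha_i(\beta_i'\otimes P^*),\ \mathrm{coev}_P\big\rangle,\end{aligned}$$
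where $\beta_i'=\mathrm{ev}_P(\beta_i\otimes P):P\to\mathbf 1$.

The zigzag identity gives $(\beta_i'\otimes P^*)\mathrm{coev}_P=\beta_i$. So the sum is
$$\sum_i\langle\alpha_i,\beta_i\rangle=\dim\mathrm{Hom}(\mathbf 1,P^*)=\dim\mathrm{Hom}(P,\mathbf 1).$$
This proves (5). Taking $P=P_{\mathbf 1}$ shows that $\zeta\ne0$. ∎

**Corollary 4.3.** *If $\mathcal C$ is nondegenerate, then $\Omega_{\mathcal C}\Omega_{\mathcal C^{rev}}\in k^\times[\mathbf 1]$. In particular, $\Omega_{\mathcal C}$ is a unit.*

*Proof.* By (T2), $\mathcal C$ is unimodular. By (T1), $\mathcal Z(\mathcal C)\simeq\mathcal C\boxtimes\mathcal C^{rev}$, and $U$ becomes the tensor product. ∎

Fix a ring homomorphism from the algebraic integers to $k$. Composing it with FPdim gives a $k$-algebra homomorphism
$$\mathrm{fp}:\mathrm{Gr}(\mathcal C)\otimes k\to k.$$
It is invariant under duality and takes the value $1$ on invertible objects.

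## 5. Proof of Theorem 1

**Proposition 5.1.** *Let $\mathcal D$ be an extension of a slightly degenerate $\mathcal B$, and let $x$ be a degree with $b(e,x)=-1$. Then every $g\in J(\mathcal D)$ of degree $2x$ satisfies $q(g)=b(g,x)$.*

*Proof.* Put $\kappa=q(g)/b(g,x)$. Since $q(g)^2=b(g,2x)$, we have $\kappa=\pm1$. Replacing $(x,g)$ by $(mx,g^m)$ with $m$ odd replaces $\kappa$ by $\kappa^{m^2}=\kappa$. So we may assume that the grading group is generated by $x$ and has order $n$, a power of $2$. In particular $n\ne0$ in $k$.

Consider
$$\mathcal S=\bigoplus_y\mathcal D_y\boxtimes\mathcal D_{-y}\subset\mathcal D\boxtimes\mathcal D^{rev}.$$
The canonical functor to $\mathcal Z(\mathcal D)$ sends $\mathcal S$ to objects whose underlying object lies in $\mathcal B$. Restricting half-braidings gives a braided tensor functor $\Psi:\mathcal S\to\mathcal Z(\mathcal B)$.

The image of $\Psi$ contains $\mathcal B^+\vee\mathcal B^-=\mathcal Z_+$. It also contains a nonzero object of $\mathcal Z_-$, because $b(e,x)=-1$. So $\Psi$ is surjective, and (T3) gives
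$$\Psi(\mathrm{reg}_{\mathcal S})=n\,\mathrm{reg}_{\mathcal Z(\mathcal B)}.$$

Pull a nonzero pairing on $\mathcal Z(\mathcal B)$ back along $\Psi$. For the resulting pairing on $\mathcal S$ we have $\omega(P)=\omega(\Psi P)$. Hence, by Corollary 4.3,
$$\mathrm{fp}(\Omega_{\mathcal S})=n\,\mathrm{fp}(\Omega_{\mathcal Z(\mathcal B)})\ne0.$$
In particular this pairing is nonzero, so $\mathcal S$ is unimodular. The projective cover of its unit is $P_{\mathbf 1}\boxtimes P_{\mathbf 1}$, so $\mathcal D$ is unimodular too.

Up to a nonzero scalar, $\Omega_{\mathcal S}=\sum_y\Omega_y\boxtimes(\Omega_{\mathcal D^{rev}})_{-y}$. Therefore $\mathrm{fp}(\Omega_y)\ne0$ for some $y=mx$.

If $m$ were even, (4) would give $[e]\Omega_y=-\Omega_y$, forcing $\mathrm{fp}(\Omega_y)=0$. So $m$ is odd. Now (4) gives
$$[g^m]\,\Omega_y^*=q(g^m)\,b(g^m,-y)\,\Omega_y=\kappa\,\Omega_y.$$
Applying fp yields $\kappa=1$. ∎

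**Lemma 5.2.** *Let $\mathcal B$ be nondegenerate or slightly degenerate. If a component $\mathcal D_x$ of an extension centralizes $\mathcal E$, then it contains an invertible object centralizing $\mathcal B$.*

*Proof.* We may assume that $x$ generates the grading group, of order $n$. Then $\mathcal B\cap\mathcal D'=\mathcal E$. Let $\mathcal F$ be the centralizer of $\mathcal B$ in $\mathcal D$. It is graded, with $\mathcal F_0=\mathcal E$. By (T1), $\mathrm{FPdim}\,\mathcal F=n\,\mathrm{FPdim}\,\mathcal E$, so the grading is faithful.

Take a simple $X\in\mathcal F_x$. The object $X\otimes X^*\in\mathcal E$ contains $\mathbf 1$ exactly once. If $\mathcal E=\mathrm{Vec}$, we are done. Otherwise it remains to exclude $e\otimes X\cong X$.

The unit of $\mathcal F$ is projective, so $\mathcal F$ is semisimple and composition is a nonzero pairing on it. For this pairing $\omega(X)\ne0$, by multiplicity one. Lemma 4.1(b) gives $\omega(e\otimes X)=-\omega(X)$. So $e\otimes X\not\cong X$. ∎

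*Proof of Theorem 1.* Each of the two hypotheses in the first sentence of the theorem implies (H) for every $\phi$. So let $\phi$ be isotropic and satisfy (H). By Theorem 2(b), we may assume $A=A_0$. Let $\mathcal D$ be a cover.

*Step 1: every monodromy is $1$ or $z$.* Each $\mu_{\phi(a)}$ is killed by all $L\in\Gamma$ with $L(z)=1$. So either $\mu_{\phi(a)}$ or $z\mu_{\phi(a)}$ is killed by all of $\Gamma$. By (H), that element is trivial.

Hypothesis (H) also shows that $\Phi$ maps $\Gamma$ onto the invertible objects of $\mathcal V$.

*Step 2: reduction of the Müger center to $\mathcal V$.* Let $R\in\mathcal E$ be the value on $\mathbf 1$ of the right adjoint of $\Phi$. It is a commutative algebra, and $\mathcal E_R\simeq\mathcal V$, with $\Phi$ becoming the free module functor [BN, §6]. The unit of $\mathcal V$ is simple, so $R$ is a simple algebra, in $\mathcal E$ and hence in $\mathcal D$.

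The counit $\Phi(R)\to\mathbf 1$ is invariant under $z$. By adjunction and Step 1, every monodromy acts on $R$ as the identity. Thus $R$ is transparent in $\mathcal D$.

It follows that $\bar{\mathcal D}=\mathcal D_R$ is braided and faithfully graded, and that the free module functor $F:\mathcal D\to\bar{\mathcal D}$ is braided. The category $\bar{\mathcal D}$ is also rigid. Indeed, $R$-bimodules form a tensor category by (T4) and (T5). Every module is a quotient of a free module, so its dual is a subobject of a free module and lies in $\bar{\mathcal D}$.

The double braiding of a module $M$ with $F(X)$ is $c^2_{M,X}$. So $\bar{\mathcal B}=\mathcal B_R$ has Müger center $\mathcal E_R\simeq\mathcal V$. Moreover $F$ maps $J(\mathcal D)$ to $J(\bar{\mathcal D})$ and preserves $q$ and $b$.

*Step 3: a matching form.* Let $\Lambda_1\supset\Lambda_0$ consist of the degrees whose components in $\bar{\mathcal D}$ centralize $\mathcal V$. It has index at most $2$ in $\Lambda$. By Lemma 5.2, $\bar{\mathcal D}$ has a section $\bar s$ on $\Lambda_1$.

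Apply Lemma 3.2 to $\bar s$, with $n_1\le2$ and all other $n_i=1$. The equations in $(*)$ with $i<j$ hold, because $d_{ij}=1$ and both sides equal $c^2_{g_i,g_j}$. The only other equation, present when $n_1=2$, is Proposition 5.1. So some form $p$ matches $\bar s$.

Take any section $s$ of $\mathcal D$ on $\Lambda_0$. Then $Fs$ and $\bar s|_{\Lambda_0}$ differ by a homomorphism from $\Lambda_0$ to the invertible objects of $\mathcal V$. Lift this homomorphism to $\Gamma$ and use it to correct $s$. Now $Fs=\bar s|_{\Lambda_0}$, so $p$ matches $s$. By Proposition 3.3, $\phi$ is realizable.

*Step 4: enumeration.* The form $(L,a)\mapsto q(L)[\phi(a),L]$ on $\Gamma\times A$ defines an extension of $\mathcal C(\Gamma,q)$. Let $\phi_0$ be its homomorphism. By (E4), $\phi$ and $\phi_0$ are induced by the same number of extensions.

The extensions inducing $\phi_0$ are exactly the pointed ones with monodromy $[\phi(a),L]$. Pointed braided fusion categories are classified by quadratic forms. Also, a braided autoequivalence of $\mathcal C(\Gamma,q)$ fixing all objects is trivial, since $\mathrm{Ext}(\Gamma,k^\times)=0$. So these extensions are classified by $\mathrm{Met}(\phi)$. ∎

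## 6. Slightly degenerate categories

From now on $\mathcal B$ is slightly degenerate. Call a braided module *even* if $\sigma_{e,-}=1$ and *odd* if $\sigma_{e,-}=-1$.

**Lemma 6.1.** *Every indecomposable exact braided module $\mathcal M$ is invertible.*

*Proof.* Let $\mathcal A_\pm$ be the images of $\mathcal Z_\pm$ in $\mathcal A=\mathrm{End}_{\mathcal B}(\mathcal M)$. Since $\alpha^+\cong\alpha^-$, equation (1) shows that $\mathcal A_+$ is the image of $\alpha^+$.

Suppose $\mathcal A_+\cap\mathcal A_-=0$. By (T4), $\mathcal A=\mathcal A_+\oplus\mathcal A_-$ is then a grading. Its sign character is a half-braiding on the unit. This defines an invertible object $\chi\in\mathcal Z(\mathcal A)\simeq\mathcal Z(\mathcal B)$ with $q(\chi)=1$. The objects $\chi$ and $e^+$ have the same double braiding with everything. Nondegeneracy gives $\chi\cong e^+$, contradicting $q(e)=-1$.

So some nonzero $X$ lies in both images. Then $\mathbf 1\subset X\otimes X^*$ lies in $\mathcal A_-$. Products of two objects of $\mathcal A_-$ lie in $\mathcal A_+$, so $\mathcal A_-\subset\mathcal A_+$. Thus $\alpha^+$ is surjective. It is an equivalence by (T3) and (T4), and (E1) applies. ∎

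**Lemma 6.2.** *An odd invertible braided module exists.*

*Proof.* The category $\mathcal Z_-$ is a nonzero odd braided module, through $\mathcal B^+$ and the double braiding. Write $\mathcal Z_-\simeq\mathcal B_S$, where $S$ is the internal endomorphism algebra of a projective generator [EGNO, §7.10].

Let $S'$ be a simple quotient algebra of $S$. Then $\mathcal B_{S'}$ is a full module subcategory of $\mathcal B_S$, so it inherits the module braiding. It is invertible by (T5) and Lemma 6.1. ∎

Let $Cl=\mathbf 1\oplus e$ be the Clifford algebra. It is simple and transparent. So $\mathcal B_{Cl}$, with $\sigma=c^2$, is an even invertible braided module.

It is not equivalent to $\mathcal B$. Its simple object $Cl$ has trivial $\sigma$ and internal endomorphism algebra $Cl$. In $\mathcal B$, the only simple objects with trivial $\sigma$ are $\mathbf 1$ and $e$, and both have internal endomorphism algebra $\mathbf 1$.

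**Lemma 6.3.** *Every even invertible braided module $\mathcal M$ is equivalent to $\mathcal B$ or $\mathcal B_{Cl}$.*

*Proof.* We first find a nonzero object on which $\sigma$ is trivial.

Take $0\ne M\in\mathcal M$, and let $V=\underline{\mathrm{End}}(M)$, with evaluation $a:V*M\to M$. There are bijections
$$\mathrm{Hom}(Y,X\otimes V)\cong\mathrm{Hom}(Y*M,X*M),\qquad f\mapsto(X*a)(f*M).\tag{9}$$
Define $\rho_X\in\mathrm{Aut}(X\otimes V)$ by $(X*a)(\rho_X*M)=\sigma_{X,M}(X*a)$. Equation (3) gives
$$\rho_{X\otimes Y}=(X\otimes\rho_Y)(c_{Y,X}\otimes V)(Y\otimes\rho_X)(c_{Y,X}^{-1}\otimes V).$$
Together with $\rho_X\otimes Y=c_{Y,X\otimes V}(Y\otimes\rho_X)c_{Y,X\otimes V}^{-1}$, this says that $\gamma_X=\rho_Xc_{X,V}^{-1}$ is a half-braiding on $V$.

The double braiding of $(V,\gamma)$ with $e^+$ is $\rho_e=\mathrm{id}$. By (1) and (T3), $(V,\gamma)$ is a quotient of some $W^+\otimes Y^-$.

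Consider the category of pairs $(M',\tau)$, where $M'\in\mathcal M$ and $\tau_X\in\mathrm{End}(X*M')$ is natural in $X$. Morphisms are required to commute with $\tau$. By the hexagon identities, $\mathcal Z(\mathcal B)$ acts on this category by
$$T*(M',\tau)=\big(T*M',\ \gamma^T_X\,(T*\tau_X)\,c_{X,T}\big).$$
We have $Y^-*(M',\mathrm{id})=(Y*M',\mathrm{id})$. By (2), we also have $Y^+*(M',\sigma)=(Y*M',\sigma)$.

By construction, $a$ is a nonzero morphism $V*(M,\mathrm{id})\to(M,\sigma)$. Composing with the quotient map and dualizing $W^+$ gives a nonzero morphism
$$(Y*M,\mathrm{id})\to({}^*W*M,\sigma).$$
So $\sigma$ is trivial on its image, and hence on a simple subobject $M_0$ of that image.

Put $E=\underline{\mathrm{End}}(M_0)$. By (2), $\sigma_{X,Y*M_0}=c^2_{X,Y}*M_0$ for all $X$ and $Y$. Naturality of $\sigma$ along $E*M_0\to M_0$, together with (9) for $M_0$, gives $c^2_{X,E}=\mathrm{id}$. So $E\in\mathrm{sVec}$. By Schur's lemma $E$ is a division superalgebra, hence is $\mathbf 1$ or $Cl$.

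Since $\mathcal M$ is exact and indecomposable, $\mathcal M\simeq\mathcal B_E$, and every object is a quotient of some $Y*M_0$. So the module braiding is $c^2$. ∎

**Lemma 6.4.** *For every invertible braided module, $[\mathcal M,Q(\mathcal M)]=1$.*

This is the algebraic form of the relation $[\iota,\eta]=0$ in $\pi_4(S^2)$. It holds in any braided 2-categorical group.

*Proof.* Work in a semistrict model with braiding $B$, and omit $\boxtimes$. Put $X=\mathcal M$, and view $L=Q(X)$ as an autoequivalence of the unit. Fix an isomorphism from $r=B_{X,X}$ to $LXX$. On $XXX$ it gives
$$r_1:=rX\cong L_0:=LXXX,\qquad r_2:=Xr\cong L_1:=XLXX.$$
The naturality cells $B_{X,L}$ and $B_{L,X}$ give two isomorphisms $u,v:L_0\to L_1$. Their ratio is the Whitehead bracket $[X,L]^{\pm1}$.

Put $h=B_{X,XX}\cong r_2r_1$ and $h'=B_{XX,X}\cong r_1r_2$. The Yang–Baxter axiom of a braided monoidal 2-category [DN, §2.2] says that the naturality cells $r_1h\Rightarrow hr_2$ and $h'r_1\Rightarrow r_2h'$ define the same cell $r_1r_2r_1\Rightarrow r_2r_1r_2$.

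Because the hexagon cells are modifications, these two naturality cells are the composites
$$L_0h\Rightarrow hL_0\overset{u}{\Rightarrow}hL_1,\qquad h'L_0\Rightarrow L_0h'\overset{v}{\Rightarrow}L_1h',$$
where the unlabelled arrows are interchange cells.

Use $u$ to identify $L_1$ with $L_0$ throughout, so that $h$ and $h'$ are both identified with $L_0^2$. By naturality, each interchange cell becomes a braiding between $L$ and $L^2$, which is the scalar $q(L)^{\pm2}=1$. So the first composite is the identity and the second is $u^{-1}v$. Hence $u=v$. ∎

*Proof of Theorem 3(a).* By Lemmas 6.2 and 6.3, the homomorphism $[-,e]:\mathrm{Pic}_{br}(\mathcal B)\to\{\pm1\}$ is surjective with kernel of order $2$. Let $\mathcal M_1,\mathcal M_2$ be the two odd classes. Lemma 6.4 gives $Q(\mathcal M_i)=1$.

An even class with $Q=1$ occurs in an extension by Lemma 3.1, so it is trivial by Lemma 5.2. Therefore $\mathcal M_i^2=1$ and $Q(\mathcal B_{Cl})=e$.

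So $\mathrm{Pic}_{br}(\mathcal B)\cong(\mathbb Z/2)^2$, and the triple $(\mathrm{Pic}_{br}(\mathcal B),Q,[-,e])$ is independent of $\mathcal B$ up to isomorphism. Apply Theorem 1 to $\mathcal B$ and to $\mathrm{sVec}$. ∎

*Proof of Theorem 3(b).* A minimal nondegenerate extension is a nondegenerate $\mathcal C\supset\mathcal B$ in which $\mathcal B'=\mathcal E$. Then $\mathcal B=\mathcal E'$ by (T1). So double braiding with $e$ makes $\mathcal C$ a $\mathbb Z/2$-extension whose nontrivial component is odd. Conversely, in any such extension $\mathcal B'=\mathcal E$ and $e$ is not transparent, so the extension is minimal nondegenerate.

There are two choices of $\phi$, given by $\mathcal M_1$ and $\mathcal M_2$. For each, an element of $\mathrm{Met}(\phi)$ is determined by the value $p(x)=p(x+e)$ on the nontrivial coset. We have $p(x)^4=1$ if $2x=0$, and $p(x)^4=-1$ if $2x=e$. All eight values occur. Theorem 1 gives $2\cdot8=16$ extensions. ∎

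## 7. Ribbon structures

*Proof of Theorem 3(c).* Let $\theta$ be a ribbon twist on $\mathcal B$. Then $\theta_e=\pm1$.

*Step 1: one of $\mathcal M_1,\mathcal M_2$ has a simple object not fixed by $e$.* Suppose $Y\in\mathcal M_1$ is simple and $f:e*Y\to Y$ is an isomorphism. After rescaling, $f$ makes $Y$ a $Cl$-module. So $(Y,f)$ is a simple object of $\mathcal B_{Cl}\boxtimes_{\mathcal B}\mathcal M_1=\mathcal M_2$. Since $c_{e,e}=-1$,
$$e*(Y,f)=(e*Y,\,-e*f)\cong(Y,-f).$$
This is not isomorphic to $(Y,f)$, because $\mathrm{End}(Y)=k$.

Let $\mathcal M$ be an odd class with such a simple object, and let $\mathcal C=\mathcal B\oplus\mathcal M$ be an extension.

*Step 2: $\theta$ extends to a twist on $\mathcal C$.* Give the identity functor of $\mathcal M$ the module structure $c^2_{X,M}(\theta_X\otimes M)$. This is an autoequivalence of the invertible braided module $\mathcal M$. Such autoequivalences are classified by $\Gamma$, so it is isomorphic to the identity or to $e*-$. Step 1 excludes the latter.

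We therefore obtain a natural automorphism $\theta$ of $\mathrm{id}_{\mathcal M}$, unique up to a scalar, such that
$$\delta_{X,Y}:=\theta_{X\otimes Y}^{-1}\,c^2_{X,Y}\,(\theta_X\otimes\theta_Y)$$
is the identity whenever $X\in\mathcal B$. Conjugating by the braiding gives the same conclusion when $Y\in\mathcal B$.

Since $c^2$ is a tensor structure on $\mathrm{id}_{\mathcal C}$, so is $\delta$. Its cocycle identity shows that $\delta|_{\mathcal M\times\mathcal M}$ is $\mathcal B$-balanced and $\mathcal B$-linear. So it is a module automorphism of the equivalence $\mathcal M\boxtimes_{\mathcal B}\mathcal M\to\mathcal B$, hence a scalar. Rescale $\theta|_{\mathcal M}$ to make this scalar $1$.

Now $\theta$ and $X\mapsto{}^*(\theta_{X^*})$ are both twists on $\mathcal C$. Their ratio is a tensor automorphism of the identity that is trivial on $\mathcal B$. So it acts on $\mathcal M$ by a sign $\epsilon$. We need $\epsilon=1$.

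*Step 3: the case $\theta_e=-1$.* The twist defines a pivotal structure, with dimension homomorphism
$$\dim:\mathrm{Gr}(\mathcal C)\otimes k\to k,\qquad\dim X=\tilde{\mathrm{ev}}_X(\theta_X\otimes X^*)\mathrm{coev}_X.$$
We have $\dim e=1$. The computation in Lemma 4.1(a) shows that $\tilde{\mathrm{ev}}_X\mathrm{coev}_X$ is invariant under duality. Hence $\dim V^*=\epsilon\dim V$ for simple $V\in\mathcal M$.

By Corollary 4.3, $\dim\Omega_0+\dim\Omega_1\ne0$. By (4), $[e]\Omega_0=-\Omega_0$, so $\dim\Omega_0=0$. Thus $\dim\Omega_1\ne0$. Since $\Omega_1^*=\Omega_1$, we get $\epsilon=1$.

*Step 4: the case $\theta_e=1$.* Here $\theta_{e\otimes Y}=-\theta_Y$ for simple $Y\in\mathcal M$. Regard $\mathcal C$ as a cover with $\Lambda=\mathbb Z$, and take the section on $2\mathbb Z$ given by $s(2)=e$. It satisfies $(*)$, because $q(e)=b(e,1)=-1$.

The construction in Proposition 3.3 gives a second extension with the same braided module $\mathcal M$. In it, the dual of $Y$ is $e\otimes Y^*$. Its twist on $\mathcal M$ agrees with the previous one up to a scalar, so its sign is $-\epsilon$. One of the two extensions is therefore ribbon. ∎

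When $\mathcal B$ is semisimple, so is every extension of it. Thus every super-modular category has a minimal modular extension, with no pseudo-unitarity assumption.

## References

- **[BN]** A. Bruguières, S. Natale, *Exact sequences of tensor categories*, Int. Math. Res. Not. (2011).
- **[CGHP]** F. Costantino, N. Geer, B. Haïoun, B. Patureau-Mirand, *Skein (3+1)-TQFTs from non-semisimple ribbon categories*, arXiv:2306.03225.
- **[CSZ]** K. Coulembier, M. Stroiński, T. Zorman, *Simple algebras and exact module categories*, arXiv:2501.06629.
- **[DGPRZ]** C. Delaney, C. Galindo, J. Plavnik, E. Rowell, Q. Zhang, *Braided zesting and its applications*, arXiv:2005.05544.
- **[DN]** A. Davydov, D. Nikshych, *Braided Picard groups and graded extensions of braided tensor categories*, Selecta Math. 27 (2021), arXiv:2006.08022.
- **[DS]** T. Décoppet, M. Stroiński, *Finite pre-tensor categories that are Morita equivalent to finite tensor categories*, arXiv:2604.10753.
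- **[EGNO]** P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, *Tensor Categories*, Amer. Math. Soc., 2015.
- **[JFR]** T. Johnson-Freyd, D. Reutter, *Minimal nondegenerate extensions*, J. Amer. Math. Soc. 37 (2024), arXiv:2105.15167.
- **[Mü]** M. Müger, *On the structure of modular categories*, arXiv:math/0201017.
- **[Ne]** C. Negron, *Quantum Frobenius and modularity for quantum groups at arbitrary roots of 1*, arXiv:2311.13797.
- **[Os]** V. Ostrik, *Pivotal fusion categories of rank 3*, arXiv:1309.4822.
- **[OY]** V. Ostrik, Z. Yu, *On the minimal extension and structure of weakly group-theoretical braided fusion categories*, arXiv:2105.01814.
- **[Sh]** K. Shimizu, *Non-degeneracy conditions for braided finite tensor categories*, Adv. Math. 355 (2019), arXiv:1602.06534.
- **[WWW]** J. Wang, X.-G. Wen, E. Witten, *A new SU(2) anomaly*, J. Math. Phys. 60 (2019).
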